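\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The M\"obius energy flow in the energy space]{The gradient flow of the M\"obius energy in the energy space, and its continuation through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We write the $L^2$ gradient flow of the M\"obius energy as a semilinear equation for the unit tangent, with a nonlinearity controlled by finite differences. This gives well-posedness for every closed curve of finite energy, that is, in the critical space $H^{3/2}$. We deduce that the flow continues uniquely through its singularities, that there are finitely many singular times, and that the solution is global in the scale-invariant time. At each singular time, finitely many critical knots split off as connected summands, and they carry exactly the energy that is lost.
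\end{abstract}

\maketitle

\section{Introduction}

The M\"obius energy, introduced by O'Hara \cite{OH}, measures the self-repulsion of a simple closed curve $\gamma\subset\R^3$. We normalize it so that round circles have energy zero:
\begin{equation}\label{E}
E(\gamma)=\iint_{\gamma\times\gamma}\Big(\frac1{|x-y|^2}-\frac1{d_\gamma(x,y)^2}\Big)\,ds_x\,ds_y-4,
\end{equation}
where $d_\gamma$ is the distance along the curve. Freedman, He and Wang \cite{FHW} proposed to deform knots into critical shapes by its $L^2$ gradient flow,
\begin{equation}\label{flow}
\partial_t^\perp\gamma=-\cH\gamma,\qquad
\cH\gamma(x)=2\,\mathrm{p.v.}\int_\gamma\Big(\frac{2(y-x)^\perp}{|y-x|^2}-\gamma_{ss}(x)\Big)\frac{ds_y}{|y-x|^2}.
\end{equation}
Here $\perp$ denotes the projection on the normal plane at $x$.

This program requires a solution which survives a concentration of energy. At such a time the only information left on the curve is that its energy is finite. One must therefore solve the Cauchy problem for arbitrary data in the energy space. The goal of this paper is to do so, to construct the flow beyond its singularities, and to determine what happens there to the energy and to the knot type.

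Our starting point is the method used by Alazard and Nguyen \cite{AN} for large critical data in the Muskat problem. They isolate an elliptic part and a transport part, bound the remainder by finite differences, and gain smallness from a frequency weight adapted to the initial datum.

\subsection{The equation and its scaling invariance}

By a \emph{curve} we mean an oriented simple closed rectifiable curve. It is parametrized on $\T=\R/\mathbb Z$ with constant speed $L$, and $\tau=\gamma'/L$ is its unit tangent. The flow is invariant under $\gamma\mapsto\mu^{-1}\gamma(\mu^3t)$, and so are the energy, the norm $\|\tau\|_{\dot H^{1/2}}$ and the time variable
\[
\sigma=\int_0^tL^{-3}\,dt.
\]
The energy is finite if and only if $\gamma$ is bi-Lipschitz and belongs to $H^{3/2}$ \cite{B1}. Thus the energy space is critical. Its elements need not be $C^1$ \cite{BR}, so they cannot in general be treated as normal graphs over a smooth curve.

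We say that $\gamma_k\to\gamma$ \emph{weakly} if the energies are bounded and, for suitable base points, the parametrizations converge uniformly. The convergence is \emph{strong} if they converge in $H^{3/2}$.

\subsection{Cauchy problem}

He \cite{He} obtained short-time existence for smooth curves. Blatt \cite{B2} treated $C^{2+\alpha}$ data and proved global existence near local minimizers. In \cite{B4} he proved an $\eps$-regularity theorem, constructed a blow-up profile at a possible singularity, and showed that smooth planar curves converge to circles. Global results for general knots are known for subcritical or regularized energies \cite{B3,LS,MSV}, where concentration is excluded. To our knowledge, there is no published well-posedness result for \eqref{flow} in the energy space, and no theory beyond a first singular time.

Our first result is the following.

\begin{theorem}\label{T1}
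For every curve $\gamma_0$ of finite energy there exist $T>0$ and a smooth solution of \eqref{flow} on $(0,T]$ which converges strongly to $\gamma_0$ as $t\to0$. It is the only smooth solution on $(0,T]$ which converges weakly to $\gamma_0$ and satisfies $E(\gamma(t))\le E(\gamma_0)$.

If $\gamma_0^k\to\gamma_0$ strongly, then $T$ can be chosen independent of $k$, and $\gamma^k(t_k)\to\gamma(t)$ strongly whenever $t_k\to t\in[0,T]$. The convergence is smooth if $t>0$.
\end{theorem}

The existence statement alone could also be derived from \cite{B4} by approximation. The uniqueness statement is what makes the continuation canonical.

A \emph{weak solution} on $[0,T)$ is a weakly continuous family of curves whose energy is finite and non-increasing, and which is a smooth solution outside a locally finite set of times. The positive times at which it is not smooth are called \emph{singular}. A \emph{critical knot} is a smooth curve, possibly unknotted, with $\cH\gamma=0$. Let $E_*$ be the infimum of the energies of critical knots which are not round circles. We will see that $E_*>0$.

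\begin{theorem}\label{T2}
Every curve $\gamma_0$ of finite energy is the initial value of a unique maximal weak solution, defined on an interval $[0,T_*)$. It has at most $E(\gamma_0)/E_*$ singular times. Moreover $\sigma\to\infty$ as $t\to T_*$, and $T_*=\infty$ unless the length tends to zero as $t\to T_*$.
\end{theorem}

In particular the scale-invariant form $\partial_\sigma^\perp\gamma=-L^3\cH\gamma$ of the flow is always globally well posed. The next result describes the singularities. We write $[\gamma]$ for the knot type and $\#$ for the connected sum.

\begin{theorem}\label{T3}
$i)$ If $T$ is a singular time, there are non-round critical knots $\beta_1,\dots,\beta_N$, with $N\ge1$, such that
\begin{equation}\label{identity}
\lim_{t\uparrow T}E(\gamma(t))=E(\gamma(T))+\sum_{j=1}^NE(\beta_j),\qquad
[\gamma(t)]=[\gamma(T)]\#[\beta_1]\#\cdots\#[\beta_N],
\end{equation}
the second identity being valid for $t<T$ close to $T$.

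$ii)$ Along a sequence of times tending to $T_*$, the curves, translated and rescaled to length one, converge weakly to a critical knot $\beta_0$. The identities \eqref{identity} hold at $T_*$ for some $N\ge0$, with $\beta_0$ in place of $\gamma(T)$.
\end{theorem}

Collecting all the critical knots $\beta$ produced along the flow, we obtain
\[
[\gamma_0]=\mathop{\#}_\beta\,[\beta],\qquad
E(\gamma_0)=\sum_\beta E(\beta)+\int_0^{T_*}\|\cH\gamma(t)\|_{L^2(ds)}^2\,dt.
\]
It follows that critical unknots are the only possible obstruction to untangling an unknot by the flow.

\begin{corollary}\label{C4}
Let $\gamma_0$ be an unknot of finite energy. Assume that no non-round critical unknot has energy at most $E(\gamma_0)$. Then the solution is smooth for all $t>0$, is global in $t$, and converges to a round circle.
\end{corollary}

These theorems are the counterparts of results for the harmonic map flow on surfaces: existence (Struwe \cite{St}), uniqueness (Freire \cite{Fr}) and the energy identity (Qing \cite{Q}, Ding and Tian \cite{DT}). We have not excluded that the length tends to zero in finite time, and we do not discuss which data produce singular times.

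\subsection{Strategy of the proof and plan of the paper}

Section~\ref{S2} contains preliminaries. In Section~\ref{S3} we decompose the equation. Decompositions of $\cH$ with principal part $(|D|^3\gamma)^\perp$ go back to \cite{He} and are used in \cite{B2,B4,BRS}. The one given here is in divergence form and contains no projection. Section~\ref{S4} contains the nonlinear estimates, and Theorem~\ref{T1} is proved in Section~\ref{S5}.

Section~\ref{S6} deals with singularities. We use no local energy inequality, and we never need the concentration points to converge. Small scales are handled by testing the equation with infinitesimal rotations. This idea comes from sphere-valued harmonic maps \cite{Sh}; see \cite{DL} for bubbling in the half-harmonic case. Bubbles are then extracted as in a profile decomposition \cite{G}. Large scales are handled by a functional of the current carried by the curve, which varies slowly along the flow.

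\subsection{Notations}
\begin{enumerate}
\item $\|\cdot\|_s$ is the norm of $H^s(\T)$, $|D|$ is the multiplier with symbol $|\xi|$, and $\|u\|_{\dot H^{1/2}}^2=\langle|D|u,u\rangle$. Functions on $\T$ are also seen as periodic functions on $\R$.
\item All curves have energy at most $E_0$. Implicit constants in $\les$ may depend on $E_0$ and on the order of differentiation.
\item We set $\delta_hu=u(\cdot+h)-u$ and
\[
M_wu=\int_0^1u(\cdot+\theta w)\,d\theta,\qquad C_w(u,v)=M_w(u\cdot v)-M_wu\cdot M_wv.
\]
\item We set $m_w=M_w\tau$ and $\Theta_w=C_w(\tau,\tau)=1-|m_w|^2$. Thus $\Theta_w(x)$ is the variance of $\tau$ on the interval $I$ with endpoints $x$ and $x+w$. We also denote it by $\Theta(I)$.
\item $G_j(\Theta)=(1-\Theta)^{-j}-1$ for $j=1,2$, and $c_0=2\pi/3$.
\end{enumerate}

\section{Preliminaries}\label{S2}

\subsection{Known results}
We use the following four facts.
\begin{enumerate}
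\item[(K1)] If $E(\gamma)\le E_0$, then $d_\gamma(x,y)\le C(E_0)|x-y|$ \cite{OH,FHW}.
\item[(K2)] One has $E\ge0$, with equality only for round circles, and $E$ is M\"obius invariant. For an \emph{open} curve, meaning one passing through infinity, $E$ is given by \eqref{E} without the constant $-4$ \cite{FHW}.
\item[(K3)] Every smooth curve is the initial value of a smooth solution of \eqref{flow} on a short time interval \cite{He,B2}. If it is close enough to a round circle in $C^{2+\alpha}$, the solution is global and converges to a round circle \cite{B2}.
\item[(K4)] A curve of finite energy at which the first variation vanishes in all smooth directions is smooth \cite{BRS}.
\end{enumerate}

\subsection{Estimates for finite differences}
We have
\begin{equation}\label{cov}
C_w(u,v)=\frac12\iint_{[0,1]^2}\big(\delta_{(\theta-\theta')w}u\cdot\delta_{(\theta-\theta')w}v\big)(\cdot+\theta'w)\,d\theta\,d\theta'.
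\end{equation}
By Plancherel's identity, on $\T$ as well as on $\R$,
\begin{equation}\label{plancherel}
2\int_\R\int C_w(u,v)\,dx\,\frac{dw}{w^2}=c_0\langle|D|u,v\rangle.
\end{equation}
The variance of $u$ on an interval $I$ is at most $\frac12\iint_{I^2}|u(s)-u(s')|^2|s-s'|^{-2}$. It is therefore $\les\|u\|_{\dot H^{1/2}}^2$, and it tends to zero uniformly as $|I|\to0$.

\begin{lemma}\label{Lfd}
For every integer $n\ge1$,
\begin{align*}
\int\|C_w(u,v)\|_{L^2}\frac{dw}{w^2}&\les\|u\|_{\dot H^{3/4}}\|v\|_{\dot H^{3/4}},\\
\int\|C_w(u,v)\|_{L^\infty}\frac{dw}{w^2}&\les\|u\|_1\|v\|_1,\\
\int\|C_w(u,v)\|_n\frac{dw}{w^2}&\les\|u\|_{5/4}\|v\|_{n+1/4}+\|u\|_{n+1/4}\|v\|_{5/4}.
\end{align*}
The first inequality also holds on $\R$.
\end{lemma}

\begin{proof}
Let $0<\alpha<1$ and $p,q\in[2,\infty]$. The Cauchy--Schwarz inequality and the embedding $\dot H^{\alpha+1/2-1/p}\subset\dot B^\alpha_{p,2}$ give
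\[
\int\|\delta_hu\|_{L^p}\|\delta_hv\|_{L^q}\frac{dh}{h^2}\les\|u\|_{\dot H^{\alpha+1/2-1/p}}\|v\|_{\dot H^{3/2-\alpha-1/q}}.
\]
Use \eqref{cov} with $(\alpha,p,q)=(\frac12,4,4)$ for the first inequality and $(\frac12,\infty,\infty)$ for the second. For the third, use $\|fg\|_n\les\|f\|_n\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_n$ and $(\alpha,p,q)=(\frac14,2,\infty)$.
\end{proof}

\subsection{The energy space}
In terms of the tangent,
\begin{equation}\label{Etau}
E(\gamma)+4=\int_{|w|\le1/2}\int_\T G_1(\Theta_w)\,dx\,\frac{dw}{w^2}.
\end{equation}
For open curves parametrized by arc length, $E$ is the same integral over $\R^2$. By (K1), $\Theta_w\le1-c$ for $|w|\le1/2$. Hence $G_j(\Theta_w)$ is comparable to $\Theta_w$, and $\|\tau\|_{1/2}\les1$. Since $H^{1/2}$ is compactly embedded in $L^2$, curves with bounded energy and position, and with length bounded below, form a weakly compact set. Under weak convergence the lengths converge, and the tangents converge in $L^2$ and weakly in $H^{1/2}$. The same compactness holds locally after rescaling.

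\begin{lemma}\label{Lspace}
$i)$ If $\gamma_k\to\gamma$ weakly, then $E(\gamma)\le\liminf E(\gamma_k)$. The convergence is strong if and only if $E(\gamma_k)\to E(\gamma)$.

$ii)$ Every curve of finite energy is a strong limit of smooth curves.
\end{lemma}

\begin{proof}
$i)$ Write $G_1(\Theta)=\Theta+\Theta^2/(1-\Theta)$. The first term contributes to \eqref{Etau} the square of a Hilbert norm equivalent to $\|\tau\|_{\dot H^{1/2}}$. The second is lower semicontinuous by Fatou's lemma. This proves the inequality, and shows that convergence of the energies implies strong convergence. Conversely,
\[
\big|\Theta_w(\tau_k)^{1/2}-\Theta_w(\tau)^{1/2}\big|\le C_w(\tau_k-\tau,\tau_k-\tau)^{1/2}.
\]
So if $\tau_k\to\tau$ in $H^{1/2}$, the bound $\Theta_w\le1-c$ persists and the energies converge.

$ii)$ Let $\zeta_\rho$ be a standard mollifier supported in $[-\rho,\rho]$, and let $\Pi(v)=v/|v|$. Then $|\tau*\zeta_\rho|\to1$ uniformly. As $\rho\to0$, the maps $v\mapsto\int_\T\Pi(\tau*\zeta_\rho+v)$ converge in $C^1$ near $v=0$. The limit vanishes at $0$, and its derivative there is $\int(I-\tau\otimes\tau)$, which is invertible. So there are $v_\rho\to0$ such that $\tau_\rho=\Pi(\tau*\zeta_\rho+v_\rho)$ has mean zero. These smooth unit fields converge to $\tau$ in $H^{1/2}$. By $i)$, they are the tangents of embedded closed curves for small $\rho$.
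\end{proof}

\subsection{Knot types}\label{Sknot}
Let $\Gamma$ have length one, and set $\Gamma^\rho=\Gamma*\zeta_\rho$. Fix $K_1$ large and then $\eps_1$ small, depending on $E_0$. For $K_1\rho\le1/4$, call $(x,\rho)$ \emph{flat} if $\Theta([x-K_1\rho,x+K_1\rho])\le\eps_1$.

If $(x,\rho)$ is flat, then $(\Gamma^\rho)'$ is within $1/4$ of a fixed unit vector for $|y-x|\le(K_1-1)\rho$. For all other $y$, (K1) gives $|\Gamma^\rho(y)-\Gamma^\rho(x)|\ge c|y-x|-2\rho>0$. Thus $\Gamma^\rho(x)$ is a regular point and is not a double point. Over a range of $\rho$ in which all points are flat, the curves $\Gamma^\rho$ are therefore isotopic.

This applies to all small $\rho$. We define $[\Gamma]$ as the knot type of $\Gamma^\rho$ for small $\rho$. It is the usual one for $C^1$ curves, and it is locally constant for strong convergence. See \cite{BGRV} for a study of knot types at this regularity.

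\section{Nonlinearity}\label{S3}

For a curve $\Gamma$ of length one, set
\begin{equation}\label{N}
\begin{aligned}
\cN(\tau)&=B\tau+2\int_{|w|\le1/2}\Big(G_1(\Theta_w)\tau-M_{-w}\big[G_2(\Theta_w)m_w\big]\Big)\frac{dw}{w^2},\\
B\tau&=-2\int_{|w|>1/2}(\tau-M_{-w}M_w\tau)\frac{dw}{w^2}.
\end{aligned}
\end{equation}
The operator $B$ is bounded on every $H^s$ and on $L^\infty$, and $\|\cN(\tau)\|_{L^1}\les1$. For open curves we integrate over $w\in\R$ in the first line and omit $B$.

\begin{proposition}[Quasilinearization formula]\label{Pquasi}
Let $\Gamma$ be a finite energy curve parametrized by arc length, either closed of length one or open. Set
\[
F=c_0|D|\tau+\cN(\tau)\in H^{-1/2}+L^1.
\]
Then, for $X$ compactly supported with $X'\in H^{1/2}\cap L^\infty$,
\[
\frac{d}{d\eps}\Big|_{\eps=0}E(\Gamma+\eps X)=\langle F,X'\rangle.
\]
In particular, if $\Gamma$ is smooth, then $H:=\cH\Gamma=-F'$.
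\end{proposition}

\begin{proof}
For an arbitrary parametrization, the squared length of an arc minus its squared chord equals
\[
\frac12\iint|\Gamma'(s)||\Gamma'(s')|\,\big|\Pi\Gamma'(s)-\Pi\Gamma'(s')\big|^2\,ds\,ds'.
\]
This shows that $E$ is differentiable for the norm $\|X'\|_{H^{1/2}\cap L^\infty}$, and that one may differentiate under the integral sign (see also \cite{BRS}). Let $A=\tau\cdot X'$. The derivative of the integrand of \eqref{E} at $(x,x+w)$ is $w^{-2}$ times
\[
G_1(\Theta_w)\big(A(x)+A(x+w)\big)-2|m_w|^{-4}m_w\cdot M_wX'+2M_wA.
\]
Since $|m_w|^{-4}=1+G_2(\Theta_w)$, the last two terms add up to
\[
2C_w(\tau,X')-2G_2(\Theta_w)\,m_w\cdot M_wX'.
\]
We conclude by \eqref{plancherel}, the symmetry between the two endpoints, and $M_w^*=M_{-w}$.
\end{proof}

Now let $\gamma$ be a smooth solution, and put $\Gamma=\gamma/L$, so that $\cH\gamma=L^{-2}H$. In the time $\sigma$ we have
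\begin{equation}\label{position}
\partial_\sigma\gamma=L(-H+\psi\tau),\qquad\frac{dE}{d\sigma}=-\|H\|_0^2,
\end{equation}
for a scalar function $\psi$. We move the base point so that $\int_\T\psi=0$. Differentiating in $x$ gives $\partial_\sigma\tau+\ell\tau=-H'+(\psi\tau)'$, where $\ell=\partial_\sigma\log L$. Taking the scalar product with $\tau$, and using $H\cdot\tau=0$, we find
\begin{equation}\label{psi}
\psi'=\ell-g,\qquad\ell=\int_\T g,\qquad\text{where } g=\tau'\cdot H.
\end{equation}
We obtain a closed semilinear equation for the tangent:
\begin{equation}\label{main}
\partial_\sigma\tau+c_0|D|^3\tau=\cN(\tau)''+(\psi\tau)'-\ell\tau=\cN(\tau)''+\psi\tau'-g\tau.
\end{equation}

\section{Nonlinear estimates}\label{S4}

In this section all curves are smooth. We set $\lambda=\|\tau\|_2^{2/3}\ge1$. By interpolation,
\begin{equation}\label{interp}
\|\tau\|_s\les\lambda^{s-1/2}\quad(\tfrac12\le s\le2),\qquad
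\|\tau'\|_{L^\infty}\les\lambda,\qquad\|\tau\|_1^3\les\|\tau\|_{5/4}^2.
\end{equation}

\subsection{The remainder term}
Since $G_j(0)=0$, the tame product and composition estimates bound the $H^n$ norm of the integrand in \eqref{N} by a multiple of $\|\Theta_w\|_n+\|\Theta_w\|_{L^\infty}\|\tau\|_n$. Lemma~\ref{Lfd} gives
\begin{equation}\label{tame}
\|\cN(\tau)\|_n\les\|\tau\|_{5/4}\|\tau\|_{n+1/4}+\|\tau\|_1^2\|\tau\|_n\qquad(n\ge1).
\end{equation}
In particular
\begin{equation}\label{basic}
\begin{gathered}
\|\cN(\tau)\|_1\les\|\tau\|_{5/4}^2,\qquad\|H\|_0\les\|\tau\|_2,\\
|\ell|+\|\psi\|_{L^\infty}+\|g\|_{L^1}\les\|\tau\|_1\|\tau\|_2\les\lambda^2.
\end{gathered}
\end{equation}

\subsection{A priori estimate}

\begin{proposition}\label{Papriori}
There are $\eps_0,c_1>0$, depending on $E_0$, with the following property. Consider a smooth initial curve and $\Lambda\ge1$ such that
\begin{equation}\label{tail}
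\|1_{|D|>\Lambda}\,\tau(0)\|_{\dot H^{1/2}}\le\eps_0.
\end{equation}
Then the solution stays smooth for $0\le\sigma\le c_1\Lambda^{-3}$. On this interval $\int\lambda^3d\sigma\les1$, the length $L$ is comparable to $L(0)$, and $\|\tau(\sigma)\|_n\le C(E_0,n,\Lambda,\sigma_0)$ for $\sigma\ge\sigma_0>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the critical norm.} Let $\tau_>=1_{|D|>\Lambda}\tau$, $y=\|\tau_>\|_{\dot H^{1/2}}$ and $z=\|\tau_>\|_{\dot H^2}$. Multiply \eqref{main} by $|D|\tau_>$. By \eqref{interp}, \eqref{basic} and $H^{1/4}\subset L^4$,
\begin{align*}
\frac12\frac{dy^2}{d\sigma}+c_0z^2
&\les\|\cN\|_1z+\|\psi\|_{L^\infty}\|\tau\|_1^2+\|\tau'\|_{L^4}\|H\|_0\big\||D|\tau_>\big\|_{L^4}\\
&\les\|\tau\|_{5/4}^2\|\tau\|_2\les(yz+\Lambda^{3/2})(z+\Lambda^{3/2}).
\end{align*}
If $\eps_0$ is small, then $\frac{d}{d\sigma}y^2+c_0z^2\les\Lambda^3$ as long as $y\le2\eps_0$. By continuity this holds up to $\sigma=c_1\Lambda^{-3}$, or up to the end of the lifespan if that comes first. Hence $\int\lambda^3d\sigma\les1$. The bound on $L$ follows from $|\ell|\les\lambda^2$.

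\emph{Step 2: higher norms.} Let $n\ge2$, $Y=\lambda^{3/2}\|\tau\|_{n-1/2}$ and $Z=Y+\|\tau\|_{n+1}$. By interpolation and \eqref{tame},
\[
\lambda\|\tau\|_n+\|\cN\|_n\les Y^{1/2}Z^{1/2},\qquad\|H\|_{n-1}\les Z.
\]
It follows that
\[
\|g\|_{n-1}\les\|\tau'\|_{L^\infty}\|H\|_{n-1}+\|\tau'\|_{W^{n-1,\infty}}\|H\|_0\les\lambda Z,
\]
and therefore $\|\psi\tau\|_n\les\lambda Z$. Multiply the first form of \eqref{main} by $|D|^{2n-1}\tau$. The right-hand side is bounded by a multiple of
\[
\|\cN\|_n\|\tau\|_{n+1}+\|\psi\tau\|_n\|\tau\|_n+|\ell|\,\|\tau\|_{n-1/2}^2\les Y^{1/2}Z^{3/2}.
\]
Since $\tau$ has mean zero, Young's inequality gives
\[
\frac{d}{d\sigma}\|\tau\|_{\dot H^{n-1/2}}^2+c_0\|\tau\|_{\dot H^{n+1}}^2\les\lambda^3\|\tau\|_{\dot H^{n-1/2}}^2.
\]
By Gronwall's lemma all norms stay bounded. By (K1) and (K3), the solution thus extends to the whole interval.

For the bounds at positive times we argue by induction on $n$, starting from $\int\|\tau\|_2^2\,d\sigma\les1$. A bound in $L^2_\sigma H^n$ provides an early time at which $\|\tau\|_{n-1/2}$ is bounded. From that time on, the last inequality bounds $\tau$ in $L^\infty_\sigma H^{n-1/2}\cap L^2_\sigma H^{n+1}$.
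\end{proof}

\subsection{The difference of two solutions}
Since $H^{1/2}\not\subset L^\infty$, we compare solutions below the critical regularity.

\begin{proposition}\label{Pdiff}
Let $\tau_1,\tau_2$ be the tangents of two smooth solutions, in the gauge of Section~\ref{S3}, and let $u=\tau_1-\tau_2$. Then
\[
\frac{d}{d\sigma}\|u\|_0^2\les\big(\|\tau_1\|_2^2+\|\tau_2\|_2^2\big)\|u\|_0^2.
\]
\end{proposition}

\begin{proof}
Square brackets denote differences, and $\tau$ stands for either tangent. Set
\[
\lambda=(\|\tau_1\|_2+\|\tau_2\|_2)^{2/3},\quad Y=\lambda^{3/2}\|u\|_0,\quad Z=Y+\|u\|_{3/2},\quad J=Y^{1/6}Z^{5/6}.
\]
Then $\|u\|_s\le\lambda^{s-3/2}J$ for $0\le s\le5/4$, and $\|u\|_{L^\infty}\les J/\lambda$.

We have $[\Theta_w]=C_w(u,\tau_1+\tau_2)$, and $[G_j(\Theta_w)]$ is the product of $[\Theta_w]$ by a smooth function of the two variances. Also $\|\Theta_w'\|_0\les\|\tau\|_1$. The Leibniz rule and Lemma~\ref{Lfd} give
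\begin{align*}
\|[\cN]\|_0&\les\|u\|_{3/4}\|\tau\|_{3/4}+\|u\|_0\|\tau\|_1^2\les\lambda^{-1/2}J,\\
\|[\cN]\|_1&\les\|u\|_{5/4}\|\tau\|_{5/4}+\|u\|_1\|\tau\|_1^2+\|u\|_{L^\infty}\|\tau\|_{5/4}^2\les\lambda^{1/2}J.
\end{align*}
Hence $\|[\cN]\|_{1/2}\les J$ and $\|[H]\|_{-1/2}\les Z$. By \eqref{main},
\begin{multline*}
\frac12\frac{d}{d\sigma}\|u\|_0^2+c_0\|u\|_{\dot H^{3/2}}^2\\
=\langle[\cN],u''\rangle-\int\big(\tfrac12\psi_1'+g_1\big)|u|^2+\int\big([\psi]\tau_2'-[g]\tau_2\big)\cdot u.
\end{multline*}
The first term on the right is $O(JZ)$. The second is $O(\lambda^2\|u\|_{L^\infty}^2)=O(J^2)$.

For the third, let $f_1$ be the primitive with mean zero of $\tau_2'\cdot u-\int\tau_2'\cdot u$. By \eqref{psi} and $\int[\psi]=0$, the third term equals $\int[g]f$, where $f=f_1-\tau_2\cdot u$. We have $\|f\|_{L^\infty}\les J/\lambda$ and $\|f'\|_0\les\lambda^{-1/2}J$. So $\|f\tau_2'\|_0\les\lambda^{-1/2}J$ and $\|f\tau_2'\|_1\les\lambda^{1/2}J$, whence $\|f\tau_2'\|_{1/2}\les J$. Since $[g]=u'\cdot H_1+\tau_2'\cdot[H]$,
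\[
\Big|\int[g]f\Big|\les\|u\|_1\|H_1\|_0\|f\|_{L^\infty}+\|[H]\|_{-1/2}\|f\tau_2'\|_{1/2}\les JZ.
\]
Finally $JZ=Y^{1/6}Z^{11/6}$ and $u$ has mean zero, so Young's inequality concludes the proof.
\end{proof}

\subsection{A compensation estimate}
Fix a nonzero even function $\chi\in C_c^\infty(-1,1)$. Set $\chi_{x,\rho}=\chi((\cdot-x)/\rho)$ and
\[
a(x,\rho)=\int_\R\tau\,|D|\chi_{x,\rho},\qquad d\nu=\frac{dx\,d\rho}{\rho^2}\quad\text{on }\T\times(0,\infty).
\]
Plancherel's identity gives $\int|a|^2d\nu=C_\chi\|\tau\|_{\dot H^{1/2}}^2$, and the same formula holds for open curves. The next result says that, below the scale $\|H\|_0^{-2/3}$, small oscillations carry little energy, however many there are.

\begin{proposition}\label{Pcomp}
We have $\|F\|_0^2\les1+\|H\|_0^{2/3}$. Moreover, for $\eps>0$ and $0<\rho_0\le1/8$,
\[
\int_{\{\rho\le\rho_0,\ |a|\le\eps\}}|a|^2\,d\nu\les\eps^{1/2}+\rho_0\big(1+\|H\|_0^{2/3}\big).
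\]
\end{proposition}

\begin{proof}
The function $F$ is bounded in $H^{-1/2}+L^1$ and $F'=-H$. Splitting it at a frequency $\Lambda\ge1$ gives $\|F\|_0\les\Lambda^{1/2}+\Lambda^{-1}\|H\|_0$. This proves the first claim.

\emph{Step 1: a pointwise bound.} Fix $(x,\rho)$ with $\rho\le1/8$. Let $e$ be a unit vector achieving
\[
q(x,\rho)=\min_{|e|=1}\int_\R\frac{\rho\,|\tau(s)-e|^2}{\rho^2+(s-x)^2}\,ds,
\]
and put $v=\tau-e$. Since $e\cdot v=-|v|^2/2$ and $\big||D|\chi_{x,\rho}(s)\big|\les\rho/(\rho^2+(s-x)^2)$, we have $|e\cdot a|\les q$.

For the other components, let $b$ be a unit vector and test $F=c_0|D|\tau+\cN$ with $\xi=\chi_{x,\rho}\,b\times\tau$. The linear term is
\[
\langle|D|\tau,\xi\rangle=a\cdot(b\times e)+\frac1{2\pi}\,b\cdot\iint_{\R^2}\frac{\chi_{x,\rho}(s')-\chi_{x,\rho}(s)}{(s-s')^2}\,v(s)\times v(s')\,ds\,ds'.
\]
The double integral is $O(q)$. To see this, take $(x,\rho)=(0,1)$. On $[-2,2]^2$ use the boundedness of the commutator $[|D|,\chi]$ on $L^2$. Elsewhere the kernel vanishes unless one variable lies in $[-1,1]$, and it decays quadratically in the other.

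In $\langle\cN,\xi\rangle$, the term containing $G_1$ vanishes because $\tau\cdot\xi=0$. For the term containing $G_2$, we use $m_w\cdot(b\times m_w)=0$. This allows us to subtract from $\chi_{x,\rho}$ its mean on $[y,y+w]$, so that
\[
|m_w\cdot M_w\xi|(y)\les\Phi(x,\rho;y,w):=\min\Big\{\frac{|w|}\rho,\frac\rho{|w|}\Big\}\,1_{\{|x-y|\le\rho+|w|\}}.
\]
Altogether, $|a|\les a_1+a_2$, where
\[
a_1=q+\int_{|w|\le1/2}\int_\T\Phi\,\Theta_w(y)\,dy\,\frac{dw}{w^2},\qquad a_2=\int_{x-\rho}^{x+\rho}(1+|F|).
\]

\emph{Step 2: integration.} We have $\int\Phi^{3/2}d\nu\les1$, uniformly in $(y,w)$. By Minkowski's inequality, the second term of $a_1$ is bounded in $L^{3/2}(\nu)$.

To bound $q$, let $I_i=[x-2^i\rho,x+2^i\rho]$. The means of $\tau$ on $I_{i-1}$ and $I_i$ differ by $O(\Theta(I_i)^{1/2})$, and the mean on $I_0$ is within $\Theta(I_0)$ of a unit vector. Hence
\[
q\les\sum_{i\ge0}(i+1)2^{-i}\Theta(I_i).
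\]
By \eqref{plancherel}, $\int\Theta(I_i)\,d\nu\les2^i$. Since $\Theta\le1$, the norm of $\Theta(I_i)$ in $L^{3/2}(\nu)$ is $O(2^{2i/3})$. Thus $\int a_1^{3/2}d\nu\les1$.

Finally, $\int_{\rho\le\rho_0}a_2^2\,d\nu\les\rho_0(1+\|F\|_0^2)$. Where $|a|\le\eps$ we have $|a|^2\les\eps^{1/2}a_1^{3/2}+a_2^2$, and the result follows.
\end{proof}

\section{Well-posedness results}\label{S5}

In this section we prove Theorem~\ref{T1}, and then estimate how far a solution can move.

\subsection{Choice of the weight}
Let $\gamma_0^k\to\gamma_0$ strongly. The tangents form a precompact subset of $H^{1/2}$. So there are a non-decreasing weight $\phi\ge1$, tending to infinity, and a constant $A$, such that
\[
\|\phi(|D|)\tau_0^k\|_{\dot H^{1/2}}\le A\quad\text{for all }k.
\]
If $\phi(\Lambda)\ge A/\eps_0$, then \eqref{tail} holds for every $k$. As in \cite{AN}, the lifespan obtained in this way depends on the weight, and not only on the critical norm.

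\subsection{Existence}
By Lemma~\ref{Lspace}, we may take the $\gamma_0^k$ smooth. Proposition~\ref{Papriori} gives solutions on a common interval, and a subsequence converges smoothly for positive times. By \eqref{position} and \eqref{basic}, $\|\partial_\sigma\gamma^k\|_0\les L\lambda^2$, and this is bounded in $L^{3/2}_\sigma$. So the limit tends to $\gamma_0$ in $L^2$, hence weakly, as $t\to0$. Moreover
\[
E(\gamma(t))\le\lim_kE(\gamma_0^k)=E(\gamma_0).
\]
By Lemma~\ref{Lspace}, $\gamma(t)\to\gamma_0$ strongly. The limit inherits the bounds of Proposition~\ref{Papriori}.

\subsection{Uniqueness and continuity}
Let $\gamma$ be a smooth solution on $(0,T]$ which tends weakly to $\gamma_0$ and satisfies $E(\gamma(t))\le E(\gamma_0)$. By Lemma~\ref{Lspace} the convergence is strong. Condition \eqref{tail} does not depend on the base point, so it holds with a fixed $\Lambda$ at all small times. Applying Proposition~\ref{Papriori} from times tending to zero, we see that $\lambda^3$ is integrable near $\sigma=0$.

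In the gauge $\int\psi=0$, it follows that $\gamma(\sigma)$ converges in $L^2$ to a constant speed parametrization of $\gamma_0$. The tangents then converge in $L^2$ too. Given two such solutions, we shift one parameter by a constant so that the two limits agree. Proposition~\ref{Pdiff} and Gronwall's lemma show that the tangents coincide. Then \eqref{psi} and \eqref{position} determine $L$, $\gamma$ and $t$ as functions of $\sigma$. This proves uniqueness.

Finally, let $\gamma_0^k\to\gamma_0$ strongly, without assuming smoothness. The solutions satisfy the same uniform bounds. By the compactness argument above and uniqueness, they converge to $\gamma$ smoothly for $t>0$. If $t_k\to0$, then $\gamma^k(t_k)\to\gamma_0$ weakly and $\limsup E(\gamma^k(t_k))\le E(\gamma_0)$. So this convergence is strong. This completes the proof of Theorem~\ref{T1}. \qed

\subsection{A displacement estimate}

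\begin{lemma}\label{Ldisp}
Let $\gamma$ be a smooth solution on an interval containing $t$ and $t'$, and let $x\in\gamma(t)$. Then
\[
\min\{\dist(x,\gamma(t')),\diam\gamma(t)\}^3\les|t-t'|\,\big|E(\gamma(t))-E(\gamma(t'))\big|.
\]
\end{lemma}

\begin{proof}
Let $\rho>0$ be the minimum. There is a vector field $\omega\in C_c^\infty(B(x,\rho))$ with $|\nabla\omega|\le1/\rho$ and $\int_{\gamma(t)}\omega\cdot d\gamma\ge c\rho$, where $c=c(E_0)$. Indeed, otherwise we could rescale to $\rho=1$ and use (K1) and Ascoli's theorem. We would obtain a bi-Lipschitz curve through the origin on which all fields supported in the unit ball have zero circulation. This is impossible, since the curve is injective.

Along the flow,
\begin{equation}\label{current}
\frac{d}{dt}\int_\gamma\omega\cdot d\gamma=-\int_\gamma\curl\omega\cdot(\cH\gamma\times\tau)\,ds.
\end{equation}
By (K1), the length of each curve inside $B(x,\rho)$ is $O(\rho)$. So the right-hand side is $O(\rho^{-1/2}\|\cH\gamma\|_{L^2})$. The circulation vanishes at time $t'$. Integrating in time and using the Cauchy--Schwarz inequality gives the result.
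\end{proof}

In particular,
\begin{equation}\label{diam}
|\diam\gamma(t)-\diam\gamma(t')|\les|t-t'|^{1/3}.
\end{equation}
Consider a smooth solution on an interval ending at $T<\infty$. Its diameter, which is comparable to its length, has a limit at $T$. Assume that this limit is positive. By Lemma~\ref{Ldisp} the curves converge in Hausdorff distance, and by \eqref{current} all circulations converge. An oriented simple curve is determined by its circulations. By weak compactness, $\gamma(t)$ therefore converges weakly to a curve $\gamma(T)$ of finite energy. Moreover, for $t$ close to $T$, the Hausdorff distance satisfies
\begin{equation}\label{haus}
d_H(\gamma(t),\gamma(T))^3\les(T-t)\int_t^T\|\cH\gamma\|_{L^2}^2\,dt'.
\end{equation}

\section{Singular times}\label{S6}

\subsection{Open critical curves}
We begin with an observation. If a distribution in $H^{-1/2}+L^1$ is a purely atomic measure, or is supported at one point, then it vanishes. Indeed, there are functions $0\le\xi_n\le1$, equal to $1$ near a given point, whose supports shrink to this point and whose $H^{1/2}$ norms tend to zero. Testing with them excludes atoms. Derivatives of Dirac masses are excluded by scaling.

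\begin{lemma}\label{Lopen}
$i)$ Let $\beta$ be an open bi-Lipschitz curve of finite energy such that $c_0|D|\tau+\cN(\tau)=0$. Then $\beta$ is a M\"obius image of a critical knot.

$ii)$ We have $E_*>0$.
\end{lemma}

\begin{proof}
$i)$ Map $\beta$ to a closed curve $\hat\beta$ of length one, with $\hat\beta(0)$ the image of infinity. A smooth variation of $\hat\beta$ supported away from $0$ corresponds to a compactly supported variation of $\beta$ with derivative in $H^{1/2}\cap L^\infty$. By (K2) and Proposition~\ref{Pquasi}, the distribution $\hat F$ associated with $\hat\beta$ is constant on the connected set $\T\setminus\{0\}$. By the observation above, it is constant on $\T$. Now apply (K4).

$ii)$ Send a point of a critical knot to infinity. The resulting open curve satisfies $\tau'=O(|s|^{-3})$, and $\tau=e+O(s^{-2})$ for a unit vector $e$. Its function $F$ is constant and belongs to $L^2$, so $F=0$. If the energy is small, then so is $\|\tau\|_{\dot H^{1/2}}$, and $\Theta\le1/2$. Lemma~\ref{Lfd} then gives, with absolute constants,
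\[
\|\tau\|_{\dot H^1}\les\|\cN(\tau)\|_{L^2}\les\|\tau\|_{\dot H^{3/4}}^2\le\|\tau\|_{\dot H^{1/2}}\|\tau\|_{\dot H^1}.
\]
So $\tau$ is constant, and the knot is a round circle.
\end{proof}

\subsection{Small scales}

\begin{proposition}\label{Pbubble}
Let $\Gamma_k$ be smooth curves of length one converging weakly to $\Gamma$. Assume that there are $\rho_k\to0$ such that
\begin{equation}\label{hyp}
\rho_k\|H_k\|_0^{2/3}\to0,\qquad\int_{\{\rho\ge\rho_k\}}|a_k-a|^2\,d\nu\to0.
\end{equation}
Then there are non-round critical knots $\beta_1,\dots,\beta_N$, with $N\ge0$, such that along a subsequence
\[
E(\Gamma_k)\to E(\Gamma)+\sum_{j=1}^NE(\beta_j),\qquad[\Gamma_k]=[\Gamma]\#[\beta_1]\#\cdots\#[\beta_N].
\]
If in addition $\|H_k\|_0\to0$, then $\Gamma$ is a critical knot.
\end{proposition}

\begin{proof}
We give $\T\times(0,\infty)$ its hyperbolic metric, whose area form is $\nu$. An interval is identified with the point formed by its center and its half-length. We pass to subsequences freely.

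\emph{Step 1: extraction of the profiles.} Since $|\tau_k|=1$, the functions $a_k$ are uniformly Lipschitz. They are also bounded in $L^2(\nu)$. So for each $\eps>0$, the set $\{\rho\le\rho_k,\ |a_k|>\eps\}$ is covered by a bounded number of unit balls centered in this set. Take $\eps=1/n$, use a diagonal argument, and identify sequences of centers which stay at bounded distance. We obtain at most countably many sequences $z_k^j=(x_k^j,r_k^j)$, with $r_k^j\le\rho_k$, whose mutual distances tend to infinity. For each $\eps$, the set above stays within a bounded distance of finitely many of them.

The rescaled tangents $\tau_k(x_k^j+r_k^j\,\cdot)$ converge in $L^2_{loc}$ to a non-constant unit field $\tau^j$. It is the tangent of an open bi-Lipschitz curve $\beta_j$, whose energy is finite by Fatou's lemma. The rescaled functions $a_k$ and $\Theta(\tau_k)$ converge locally uniformly to those of $\tau^j$.

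\emph{Step 2: the energy identity.} Split $\int|a_k|^2d\nu$ into three parts: the region $\rho\ge\rho_k$, the balls of Step 1, and the rest. By \eqref{hyp} and Proposition~\ref{Pcomp}, the last part is $O(\eps^{1/2})+o(1)$. Letting $k\to\infty$ and then $\eps\to0$, we get
\[
\limsup_k\|\tau_k\|_{\dot H^{1/2}}^2\le\|\tau\|_{\dot H^{1/2}}^2+\sum_j\|\tau^j\|_{\dot H^{1/2}}^2.
\]
By \eqref{plancherel}, each of these squared norms is the same multiple of the corresponding integral of $\Theta$. Comparing with Fatou's lemma, we obtain the following tightness property. For every $\eta>0$ there are $\rho_*>0$, $K$ and $n$ such that, for large $k$,
\begin{equation}\label{tight}
\int_{U_k}\Theta(\tau_k)\,d\nu\le\eta,\qquad
U_k=\big\{z=(x,\rho):\ \rho\le\rho_*,\ \dist(z,z_k^j)\ge K\text{ for all }j\le n\big\}.
\end{equation}
Outside $U_k$ we can pass to the limit in \eqref{Etau}. Since $G_1(\Theta)\les\Theta$, we find
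\[
E(\Gamma_k)\to E(\Gamma)+\sum_jE(\beta_j).
\]

\emph{Step 3: the profiles are critical.} Fix $j$ and rescale the identity $F_k=c_0|D|\tau_k+\cN(\tau_k)$ around $z_k^j$. The left-hand side tends to zero in $L^2_{loc}$, since $r_k^j\|F_k\|_0^2\to0$. The term containing $B$ also tends to zero, and the term containing $|D|$ passes to the limit in the sense of distributions.

In the integral \eqref{N}, the part $|w|\ge\eta$ of the rescaled variables converges by dominated convergence. The part $|w|\le\eta$ is controlled by the integral of $\Theta$ over this region. By \eqref{tight}, and up to an arbitrarily small error, the latter comes from $\beta_j$ itself and from finitely many balls around other points $z_k^i$. The contribution of $\beta_j$ vanishes as $\eta\to0$. Each of the other balls either leaves the region considered or shrinks to a point of the line.

Hence $c_0|D|\tau^j+\cN(\tau^j)$ is a purely atomic measure, and so it vanishes. By Lemma~\ref{Lopen}, $\beta_j$ is the image of a non-round critical knot under an orientation-preserving M\"obius map. We denote this knot by the same letter. Since $E(\beta_j)\ge E_*$, there are finitely many profiles.

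If $\|H_k\|_0\to0$, then $F_k$ converges in $L^2$ to a constant. The same argument, without rescaling, shows that $c_0|D|\tau+\cN(\tau)$ equals this constant. By (K4), $\Gamma$ is a critical knot.

\emph{Step 4: the knot type.} If $I\subset I'$, then $|I|\Theta(I)\le|I'|\Theta(I')$. So \eqref{tight} also gives pointwise smallness of $\Theta$. In the terminology of \S\ref{Sknot}, there are $\rho_*$ and $K$ such that, for large $k$, every $(x,\rho)$ with $\rho\le\rho_*$ is flat unless
\[
r_k^j/K<\rho<Kr_k^j\quad\text{and}\quad|x-x_k^j|<Kr_k^j\quad\text{for some }j.
\]
We may assume that any two scales $r_k^j$ are either equal or have a ratio tending to $0$ or $\infty$. As $\rho$ increases from $0$ to $\rho_*$, the type of $\Gamma_k^\rho$ can change only in the windows $[r_k/K,Kr_k]$, where $r_k$ is one of these scales.

Consider such a window. For each $j$ with $r_k^j=r_k$, let $B_j$ be the ball of center $\Gamma_k(x_k^j)$ and radius $K'r_k$, where $K'\gg K$. These balls are disjoint for large $k$. Inside $B_j$, after rescaling, $\Gamma_k^\rho$ converges in $C^1$ to the mollification of $\beta_j$ at scale $\rho/r_k$, uniformly over the window.

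Recall that $\tau^j=e_j+O(s^{-2})$. So, for $K'$ large, all these curves cross $\partial B_j$ exactly twice, and transversally. Increasing $K$ beforehand if necessary, the arc inside $B_j$ has the knot type of $\beta_j$ for $\rho=r_k/K$. For $\rho=Kr_k$ its tangent is uniformly close to $e_j$, so it is unknotted. Outside the balls all points are flat, so the exterior arcs move by an isotopy. Thus crossing the window removes exactly the summands $[\beta_j]$ with $r_k^j=r_k$.

Finally $\Gamma_k^{\rho_*}\to\Gamma^{\rho_*}$ in $C^1$, and the limit has type $[\Gamma]$ if $\rho_*$ is small.
\end{proof}

\subsection{Large scales}
We now check the hypothesis \eqref{hyp} at a finite time.

\begin{proposition}\label{Plarge}
Let $\gamma$ be a smooth solution on an interval ending at $T<\infty$, whose length does not tend to zero. Then there are times $t_k\uparrow T$ such that the normalized curves $\Gamma_k=\Gamma(t_k)$ and $\Gamma=\Gamma(T)$ satisfy \eqref{hyp} for some $\rho_k\to0$.
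\end{proposition}

\begin{proof}
By scaling we may assume that $L(T)=1$. Since $\|\cH\gamma\|_{L^2}^2$ is integrable in time, we can choose $t_k\uparrow T$ with $(T-t_k)\|H_k\|_0^2\to0$. Set
\[
R_k=(T-t_k)^{1/3},\qquad\delta_k=R_k+\int_{t_k}^T\|\cH\gamma\|_{L^2}^2\,dt\longrightarrow0.
\]
The ratio $\delta_k^{1/5}/\delta_k^{1/4}$ tends to infinity. By the pigeonhole principle there are $\rho_k\in[R_k\delta_k^{1/4},R_k\delta_k^{1/5}]$ and $K_k\to\infty$ such that
\begin{equation}\label{gap}
\sum_{1/K_k\le\rho_k|\xi|\le K_k}|\xi|\,|\hat\tau_k(\xi)|^2\to0.
\end{equation}
The first condition in \eqref{hyp} holds since $\rho_k\le R_k$.

\emph{Step 1: no concentration above $\rho_k$.} We claim that
\begin{equation}\label{noconc}
\lim_{\eta\to0}\ \limsup_{k\to\infty}\ \sup_{x,\ |w|\le\eta}\ \frac{w^2}{w^2+\rho_k^2}\,\Theta_w(\tau_k)(x)=0.
\end{equation}
Otherwise, along a subsequence, the variance of $\tau_k$ is bounded below on intervals of length $w_k\to0$, with $w_k\gtrsim\rho_k$. Rescale by $w_k$ around these intervals. By \eqref{haus}, the distance between $\gamma(t_k)$ and $\gamma(T)$ is $O(R_k\delta_k^{1/3})=o(w_k)$. The rescalings of the fixed curve $\gamma(T)$ converge to a straight line, since it is bi-Lipschitz and its variances tend to zero at small scales. So the rescalings of $\gamma(t_k)$ converge to the same line, with convergence of the tangents in $L^2_{loc}$. This is a contradiction.

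\emph{Step 2: a slowly varying functional.} Introduce
\[
W_\rho(\gamma)=\iint_{\gamma\times\gamma}\kappa_\rho(|x-y|)\,dx\cdot dy,\qquad
\kappa_\rho(r)=\frac{r^2-\rho^2}{(r^2+\rho^2)^2}.
\]
Its $L^2$ gradient at $x$ is
\[
2\int_\gamma\kappa_\rho'(|x-y|)\ \tau_x\times\Big(\frac{x-y}{|x-y|}\times\tau_y\Big)\,ds_y.
\]
It contains no curvature. In the parameter variables, and for lengths close to one, the integrand is
\[
O\big((|w|+\rho)^{-3}\,|\tau(x+w)-m_w(x)|\big).
\]
We have $\iint|\tau(x+w)-m_w(x)|^2w^{-2}\,dx\,dw\les\|\tau\|_{\dot H^{1/2}}^2$. So the Cauchy--Schwarz inequality in $w$ bounds the $L^2$ norm of the gradient by $O(\rho^{-3/2})$. For fixed $\rho$, the functional $W_\rho$ is weakly continuous. Hence
\begin{equation}\label{slow}
\big|W_{\rho_k}(\gamma(t_k))-W_{\rho_k}(\gamma(T))\big|\les\rho_k^{-3/2}R_k^{3/2}\delta_k^{1/2}\le\delta_k^{1/8}\to0.
\end{equation}

\emph{Step 3: expansion of the functional.} We have $W_\rho(\gamma)=W_{\rho/L}(\gamma/L)$. For a curve of length one, the integrand is
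\[
\kappa_\rho\big(|w|\sqrt{1-\Theta_w}\big)\big(1-\tfrac12|\delta_w\tau|^2\big)
=\kappa_\rho(w)-\tfrac12\kappa_\rho(w)|\delta_w\tau|^2-\tfrac12w\kappa_\rho'(w)\Theta_w+\mathcal E,
\]
where
\[
|\mathcal E|\les\frac{\Theta_w(\Theta_w+|\delta_w\tau|^2)}{w^2+\rho^2}.
\]
The integral of $\mathcal E$ has the same limit for the two terms in \eqref{slow}. This follows from dominated convergence for $|w|\ge\eta$, and from \eqref{noconc} for $|w|\le\eta$. In the other three terms we extend the integration from $|w|\le1/2$ to $w\in\R$. The error again has the same limit for both curves.

Now $\int_\R\kappa_\rho(w)\cos(\xi w)\,dw=-\pi|\xi|e^{-\rho|\xi|}$, and in particular $\int_\R\kappa_\rho=0$. The symbols of the quadratic forms $\int|\delta_w\tau|^2dx$ and $\int\Theta_w\,dx$ are respectively $2(1-\cos\xi w)$ and $1-2(1-\cos\xi w)/(\xi w)^2$. So the three terms add up to $-\sum_\xi|\xi|\,p(\rho|\xi|)\,|\hat\tau(\xi)|^2$, where
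\[
p(u)=\pi e^{-u}-\frac\pi{u^3}\int_0^uv^2e^{-v}\,dv.
\]
The function $p$ is bounded and continuous, with $p(0)=c_0\ne0$ and $p(\infty)=0$. From \eqref{slow} and \eqref{gap} we deduce
\[
\sum_{\rho_k|\xi|\le1}|\xi|\,|\hat\tau_k|^2\to\|\tau\|_{\dot H^{1/2}}^2.
\]
Together with the weak convergence, this gives $\sum_{\rho_k|\xi|\le1}|\xi|\,|\hat\tau_k-\hat\tau|^2\to0$. Finally,
\[
\int_{\{\rho\ge\rho_k\}}|a_k-a|^2\,d\nu=\sum_\xi|\xi|\,|\hat\tau_k-\hat\tau|^2\int_{\rho_k|\xi|}^\infty|\hat\chi(u)|^2\,du.
\]
This tends to zero by the previous convergence, by \eqref{gap}, and because $\int_{K_k}^\infty|\hat\chi|^2\to0$.
\end{proof}

\subsection{End of the proof}

$\bullet$ \emph{Construction of the solution and singular times.}
Start with the solution given by Theorem~\ref{T1}, and extend it as a smooth solution up to a maximal time $T_1$. If $T_1=\infty$, or if the length tends to zero, set $T_*=T_1$.

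Otherwise there is a weak limit $\gamma(T_1)$, and Propositions~\ref{Plarge} and~\ref{Pbubble} apply. The energy is monotone, and the knot type is constant on intervals of smoothness. This gives \eqref{identity}. If $N$ were zero, then $\gamma(t_k)\to\gamma(T_1)$ strongly by Lemma~\ref{Lspace}. Theorem~\ref{T1} would then extend the smooth solution beyond $T_1$, a contradiction. So $N\ge1$, and the energy drops by at least $E_*$.

We restart the flow from $\gamma(T_1)$ by Theorem~\ref{T1}. After at most $E(\gamma_0)/E_*$ restarts the procedure stops. This gives a weak solution on an interval $[0,T_*)$, where either $T_*=\infty$ or the length tends to zero at $T_*$. It is maximal, since lengths converge under weak convergence. This also proves Theorem~\ref{T3}$\,i)$.

$\bullet$ \emph{Uniqueness.}
Suppose that two weak solutions agree on $[0,t_0)$, or that $t_0=0$. They agree at $t_0$ by weak continuity. Just after $t_0$, both are smooth and have energy at most $E(\gamma(t_0))$. By Theorem~\ref{T1}, they agree beyond $t_0$.

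$\bullet$ \emph{Behavior at $T_*$.}
By \eqref{diam}, $L^3\le C(1+t)$ if $T_*=\infty$, and $L^3\le C(T_*-t)$ near $T_*$ otherwise. In both cases $\sigma\to\infty$. This completes the proof of Theorem~\ref{T2}.

Since $\int\|H\|_0^2\,d\sigma\le E(\gamma_0)$, there are times $t_k\to T_*$ with $\|H_k\|_0\to0$. After translations and extraction, the normalized curves converge weakly. For each fixed $\rho_0>0$, we have $a_k\to a$ in $L^2(\{\rho\ge\rho_0\},\nu)$. So \eqref{hyp} holds if $\rho_k\to0$ slowly enough. Proposition~\ref{Pbubble} gives Theorem~\ref{T3}$\,ii)$.

$\bullet$ \emph{Proof of Corollary~\ref{C4}.}
Every connected summand of the unknot is trivial. So all the critical knots in Theorem~\ref{T3} are unknots with energy at most $E(\gamma_0)$. By assumption, there is then no singular time, $N=0$ at $T_*$, and $\beta_0$ is a round circle. Thus $\Gamma(t_k)\to\beta_0$ strongly. By Theorem~\ref{T1}, the solutions issued from $\Gamma(t_k)$ converge smoothly to this circle at a fixed positive time. We conclude by (K3) and scaling. \qed

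\end{document}
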